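# The Yamabe problem for rough metrics in all dimensions, at the critical Sobolev regularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the Yamabe problem on every closed manifold of dimension $n\ge3$ for uniformly elliptic metrics of class $W^{1,n}\cap L^\infty$. The main step is the Aubin–Schoen inequality at this regularity: the Yamabe constant is smaller than that of the sphere unless the metric is conformally round. In particular, this answers a question of Avalos, Cogo and Royo Abrego about $W^{2,q}$ metrics with $q>n/2$. The exponent $n$ is sharp: existence fails for some continuous metrics that lie in $W^{1,p}$ for every $p<n$.

## 1. Introduction

Let $M$ be a closed connected smooth manifold of dimension $n\ge3$, and let $g_0$ be the round metric on $\mathbb S^n$. Put
$$2^*=\frac{2n}{n-2},\qquad c_n=\frac{n-2}{4(n-1)},\qquad S=\frac{n(n-2)}4|\mathbb S^n|^{2/n}.$$

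Call a Riemannian metric $g$ **admissible** if, in every chart, $g_{ij}\in W^{1,n}_{loc}$ and $g_{ij},g^{ij}\in L^\infty_{loc}$. Such a metric need not be continuous. The class contains all $W^{1,p}$ metrics with $p>n$, and hence all $W^{2,q}$ metrics with $q>n/2$ and all $H^s$ metrics with $s>n/2$.

The scalar curvature of an admissible metric is a distribution, and
$$E_g(u)=\int_M\big(|du|_g^2+c_nR_gu^2\big)\,dv_g$$
is a bounded quadratic form on $H^1(M)$; see (2.1). The Yamabe constant is
$$Y(g)=\inf_{u\neq0}\frac{E_g(u)}{\|u\|_{L^{2^*}(g)}^2}.$$
In this normalization $Y(g_0)=S$, the sharp Sobolev constant of $\mathbb R^n$.

### Previous results

For smooth metrics, Yamabe, Trudinger, Aubin and Schoen proved that $Y(g)$ is attained; see [LP]. For rough metrics, the best results known to me are the following.

* Maxwell [Max] treated the case $Y(g)\le0$ for $H^s$ metrics. Zhang [Zh] proved existence for $W^{1,p}$ metrics, $p>n$, assuming $Y(g)<S$.
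* Madani [Mad] treated $W^{2,q}$ metrics, $q>n$, that are smooth near some point.
* Avalos, Cogo and Royo Abrego [ACR1] solved the problem for $W^{2,q}$ metrics, $q>3$, on orientable 3-manifolds. This is the basis of their regularity theorem for conformal classes [ACR2]. In [ACR3] they reached $q>2$ on orientable 3-manifolds, assuming that the Cotton tensor lies in $L^q$.

The main question posed in [ACR1] is whether the Yamabe problem is solvable for all $W^{2,q}$ metrics with $q>n/2$, in all dimensions. The obstacle is the strict inequality $Y(g)<S$. Its classical proof uses either the Weyl tensor at a point or the constant term of a Green function, and a rough metric need have neither.

### New results

**Theorem A.** *Let $g$ be an admissible metric on $M$.*

1. *$Y(g)\le S$. If $Y(g)=S$, there is a homeomorphism $\Phi:M\to\mathbb S^n$, of class $W^{2,s}$ for all $s<n$, such that $\Phi^*g_0=u^{4/(n-2)}g$ with $\log u\in W^{1,n}(M)$.*
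2. *In all cases, $Y(g)$ is attained by a function $u>0$ with $\log u\in W^{1,n}(M)$. The metric $u^{4/(n-2)}g$ has constant scalar curvature.*
3. *If $g\in W^{1,p}$ with $n<p<\infty$, then $\log u\in W^{1,p}$, and the map $\Phi$ in (1) is a $W^{2,p}$ diffeomorphism. If $g\in W^{k,q}$ with $k\ge2$ and $n/2<q<\infty$, then $u\in W^{k,q}$.*

No orientability or spin assumption is made. The exponents cannot be lowered.

**Theorem B.** *Consider metrics that are continuous, smooth outside one point, and belong to $W^{1,p}\cap W^{2,q}$ for all $p<n$ and $q<n/2$.*

1. *Every $M$ carries such a metric for which no conformal metric of finite volume has constant scalar curvature outside that point.*
2. *$\mathbb S^n$ carries such a metric for which $E_g$ is bounded on $H^1$, $0<Y(g)<S$, and $Y(g)$ is not attained.*

Earlier examples of nonexistence were orbifolds [Vi] and edge-cone spheres [AM].

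The one deep external input is the positive mass inequality for smooth metrics.

**Positive mass theorem.** *Let $(N^n,\gamma)$ be smooth, complete and scalar-flat. Suppose that outside a compact set it is the exterior of a Euclidean ball with metric $v^{4/(n-2)}\delta$, where $v=1+\alpha|x|^{2-n}+O(|x|^{1-n})$ is harmonic. Then $\alpha\ge0$.*

This is classical for $n\le7$ [SY1, Sch] and for spin manifolds [Wi]. For non-spin manifolds of dimension $n\ge8$ we rely on the theorem in all dimensions; see [SY2] and [BW, Corollary 1.6]. The latter assumes positive scalar curvature, to which one reduces by a small conformal change.

### Strategy

Suppose $Y(g)\ge S$, and send a typical point of $M$ to infinity. The resulting end may decay far too slowly to have a mass. The central step (Sections 4 and 5) shows that the inequality $Y(g)\ge S$ itself forces $\partial g\in L^2$ on the end, in suitable coordinates. A mass can then be defined. It must vanish, so the blown-up metric is Ricci-flat (Section 6). Comparing the Ricci-flat metrics obtained from different points produces the map to the sphere (Section 7).

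Several ingredients have known origins. Correcting a bubble by a vector field is an idea of Brendle [Br]. Describing the mass by an infimum is in the spirit of [HH] and [DO]. The variation argument giving Ricci-flatness is that of [SY1].

## 2. Preliminaries

### The energy

Fix a smooth background metric $b$. Let $J=dv_g/dv_b$, and let $\Gamma$ be the difference of the Levi-Civita connections of $g$ and $b$. Then $JR_g=\operatorname{div}_bV+F$, where
$$V^i=J\big(g^{jk}\Gamma^i_{jk}-g^{ij}\Gamma^k_{jk}\big),\qquad F=Jg^{ij}\big(R^b_{ij}+\Gamma^k_{il}\Gamma^l_{jk}-\Gamma^k_{ij}\Gamma^l_{kl}\big).$$
As in [LL], we define
$$E_g(u)=\int\big(J|du|_g^2-2c_nu\,du(V)+c_nFu^2\big)\,dv_b.\tag{2.1}$$
For compactly supported $u$ this is independent of $b$. We write $E_g(\cdot,\cdot)$ for the bilinear form and $L_g=-\Delta_g+c_nR_g$ for the associated operator.

If $g$ is admissible, then $V\in L^n_{loc}$ and $F\in L^{n/2}_{loc}$. Multiplication by an $L^n$ function is compact from $H^1$ to $L^2$. Hence the last two terms of (2.1) are sequentially weakly continuous.

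If $g=b(e^h\cdot,\cdot)$ with $h$ a trace-free symmetric endomorphism field, we write $g=be^h$, or $g=e^h$ when $b=\delta$. In this case
$$J=1,\qquad V=-\operatorname{div}e^{-h},\qquad F=g^{ij}\big(R^b_{ij}+\Gamma^k_{il}\Gamma^l_{jk}\big).\tag{2.2}$$

### Weak metrics

Let $\mathcal W=\bigcap_{s<n}W^{1,s}_{loc}$. This is an algebra contained in $L^s_{loc}$ for all $s<\infty$. By Trudinger's inequality, it contains $e^w$ whenever $w\in W^{1,n}_{loc}$.

A **weak metric** is a metric $\gamma=v^{4/(n-2)}g$ with $g$ admissible and $\log v\in W^{1,n}_{loc}$. The components of $\gamma$ and $\gamma^{-1}$ lie in $\mathcal W$, and its Christoffel symbols lie in $L^n_{loc}$. Since $L^{n/2}_{loc}\subset W^{-1,n}_{loc}$, its Ricci tensor lies in $W^{-1,n}_{loc}$ and can be multiplied by elements of $\mathcal W$.

Mollifying $g$ and $\log v$ gives convergence in each of these spaces. The following smooth identities therefore remain valid.

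**(C1)** If $u,u'\in\mathcal W$ and one of them has compact support, then $E_\gamma(u,u')=E_g(vu,vu')$. If $\log v$ is locally bounded, $\mathcal W$ can be replaced by $H^1_{loc}$.

**(C2)** If $\log\sigma\in W^{1,n}_{loc}$, then, with derivatives taken with respect to $\gamma$,
$$\operatorname{Ric}_{\sigma^{-2}\gamma}=\operatorname{Ric}_\gamma+(n-2)\frac{\nabla^2\sigma}\sigma+\Big(\frac{\Delta\sigma}\sigma-(n-1)\frac{|d\sigma|^2}{\sigma^2}\Big)\gamma.$$

**(C3)** If $\kappa$ is a smooth compactly supported symmetric tensor, then
$$\frac d{dt}\Big|_{t=0}E_{g+t\kappa}(v)=-c_n\int v^2\big\langle\operatorname{Ric}_\gamma-\tfrac12R_\gamma\gamma,\kappa\big\rangle_g\,dv_g.$$
Only the integrand of (2.1) on $\operatorname{supp}\kappa$ enters the left side.

A **gauge map** is a map $\Psi=\mathrm{id}+X$ of $\mathbb R^n$ with $X\in W^{2,n}_{loc}$ and $|DX|\le\frac12$.

**(C4)** Pullback by a gauge map preserves admissible metrics, weak metrics, the energy of compactly supported functions, and the equation $\operatorname{Ric}=0$.

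Indeed, the mollifications $\Psi_j$ of $\Psi$ are uniformly bi-Lipschitz diffeomorphisms converging in $W^{2,n}_{loc}$. Thus the pullbacks by $\Psi_j$ of the mollified data converge in the spaces above. For the last assertion, note also that the pushforwards by $\Psi_j$ of a test tensor density are bounded in $W^{1,n}$.

### Positive solutions

**Lemma 2.1.** *Let $g$ be admissible on a connected manifold. Suppose $g\in W^{1,p}_{loc}$ and $f\in L^{p/2}_{loc}$, where $n\le p<\infty$. If $u\in H^1_{loc}$ is a nonnegative, nonzero solution of $L_gu=fu$, then $u>0$ a.e. and $\log u\in W^{1,p}_{loc}$. The quotient of two such solutions is positive, continuous, and in $W^{1,s}_{loc}$ for all $s<\infty$.*

*Proof.* On a coordinate ball $B$ the equation reads $\mathcal Lu+Pu=0$. Here $\mathcal L=-\partial_i(a^{ij}\partial_j)$ with $a^{ij}=Jg^{ij}$, and $P=c_n(\operatorname{div}V+F)-Jf$. The coefficients $a^{ij}$ are bounded, uniformly elliptic and of vanishing mean oscillation. Hence $\mathcal L:W^{1,s}_0(B)\to W^{-1,s}(B)$ is an isomorphism for $1<s<\infty$ [DF].

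Replace $V,F,f$ by zero outside a small concentric ball $B'$. Since $L^{p/2}\subset W^{-1,p}$, this makes $P$ small in $W^{-1,p}(B)$. The contraction principle gives a small $w\in W^{1,p}_0(B)$ with
$$\mathcal Lw=a(\partial w,\partial w)-P.$$
Then $e^w$ solves the original equation on $B'$.

Set $z=e^{-w}u$, which lies in $W^{1,s}(B')$ for $s<2$. Test the equation for $u$ with $e^w\varphi$ and the equation for $e^w$ with $u\varphi$. Subtracting gives
$$\partial_i(e^{2w}a^{ij}\partial_jz)=0,\qquad\text{and hence}\qquad\mathcal Lz=2a(\partial w,\partial z).$$

Suppose $z\in W^{1,s}_{loc}$ with $s>\frac n{n-1}$, and let $s<t<\infty$ satisfy $\frac1t\ge\frac1s-\frac1n$. For a sufficiently small ball $B''\subset B'$, the norm $\|\partial w\|_{L^n(B'')}$ is small. Thus
$$\mathcal L'=\mathcal L-2\cdot\mathbf 1_{B''}\,a(\partial w,\partial\,\cdot)$$
is an isomorphism $W^{1,r}_0(B)\to W^{-1,r}(B)$ for $r=s$ and for $r=t$. For $\chi\in C_c^\infty(B'')$,
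$$\mathcal L'(\chi z)=-\partial_i(za^{ij}\partial_j\chi)-a(\partial z,\partial\chi)-2z\,a(\partial w,\partial\chi)\in W^{-1,t}.$$
Therefore $\chi z\in W^{1,t}$. By iteration, $z\in W^{1,t}_{loc}(B')$ for every $t<\infty$.

Since $\|\partial w\|_n$ is small, $e^{2w}$ is an $A_2$ weight by the John–Nirenberg inequality. The Harnack inequality for such weights [FKS] shows that $z>0$ everywhere on $B'$ or $z\equiv0$ on $B'$. Connectedness excludes the second case. Both assertions follow from $u=e^wz$, because $w$ does not depend on $u$. ∎

## 3. Existence below the threshold

This step is standard for continuous metrics. Discontinuous ones require the following lemma. We write $\dot H^1$ for the completion of $C_c^\infty$ in the norm $\|du\|_2$, and put $\vartheta=2/2^*$.

**Lemma 3.1.** *For every $\varepsilon>0$ there is $C_\varepsilon$ such that*
$$E_g(u)\ge(S-\varepsilon)\|u\|_{2^*}^2-C_\varepsilon\|u\|_2^2\qquad\text{for all }u\in H^1(M).$$

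*Proof.* Fix $\Lambda$. Let $S(\eta)$ be the infimum of $\int_{\mathbb R^n}\langle e^{-h}\partial u,\partial u\rangle$ over all $u\in\dot H^1(\mathbb R^n)$ with $\|u\|_{2^*}=1$ and all trace-free symmetric $h$ with $|h|\le\Lambda$ and $\|\partial h\|_n\le\eta$. We claim that $S_0=\lim_{\eta\to0}S(\eta)$ is at least $S$.

Take a sequence $(h_j,u_j)$ realizing $S_0$, with $\|\partial h_j\|_n\to0$. The problem is invariant under translations and dilations. A bounded sequence in $\dot H^1$ that does not tend to zero in $L^{2^*}$ has, after translations and dilations, a subsequence with a nonzero weak limit [So]. So we may assume that $u_j\rightharpoonup u\ne0$ and that $h_j$ converges a.e. to a constant matrix. With $t=\|u\|_{2^*}^{2^*}\in(0,1]$, the Brezis–Lieb lemma gives
$$S_0\ge St^\vartheta+S_0(1-t)^\vartheta\ge St^\vartheta+S_0(1-t^\vartheta).$$
This proves the claim.

In a chart, $g$ is conformal to $e^h=(\det g)^{-1/n}g$. Let $B$ be a small ball, $h_B$ the mean of $h$ on $B$, and $\chi$ a standard cutoff in $B$ equal to $1$ on $\frac12B$. By Poincaré's inequality, $h_B+\chi(h-h_B)$ has small gradient in $L^n(\mathbb R^n)$. For functions supported in $\frac12B$, the lower-order terms of (2.1) are also small compared with $\|\partial u\|_2^2$. By the claim and (C1), $E_g(u)\ge(S-\varepsilon)\|u\|^2_{2^*}$ for these functions.

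Finally, take a partition of unity $\sum\chi_i^2=1$ subordinate to such balls and use
$$E_g(u)=\sum E_g(\chi_iu)-\sum\int|d\chi_i|^2u^2\,dv_g,\qquad\sum\|\chi_iu\|_{2^*}^2\ge\|u\|^2_{2^*}.\tag{3.1}$$
∎

**Proposition 3.2.** *If $Y(g)<S$, then $Y(g)$ is attained by some $u\ge0$.*

*Proof.* By (2.1), $E_g(u)\ge c\|du\|_2^2-C\|u\|^2_{2^*}$. So $Y=Y(g)$ is finite, and a normalized minimizing sequence has a subsequence $u_j\rightharpoonup u$. With $t=\|u\|_{2^*}^{2^*}$, Lemma 3.1 and the Brezis–Lieb lemma give
$$Y=E_g(u)+\lim E_g(u_j-u)\ge Yt^\vartheta+S(1-t)^\vartheta.$$
Whatever the sign of $Y$, this forces $t=1$. Then $|u|$ is a minimizer. ∎

## 4. Sending a point to infinity

**In Sections 4–7 we assume $Y(g)\ge S$.**

Call $o\in M$ **good** if, in a chart centered at $o$, we have $\int_{B_r}|\partial g|^n=O(r^n)$ as $r\to0$. By Lebesgue's theorem almost every point is good.

Let $\mathcal H$ be the space of trace-free symmetric matrix fields $h$ on $\mathbb R^n$ with
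$$h\in L^{2n}\cap L^\infty,\qquad\partial h\in L^{2n/3}\cap L^n.$$

Fix a good point $o$ and coordinates $z$ centered there. By Poincaré's inequality on dyadic balls, after a linear change of coordinates we have $\int_{B_r}|g-\delta|^n=O(r^{2n})$. Write $(\det g)^{-1/n}g=e^{h_0}$.

In the coordinates $x=z/|z|^2$, the metric is conformal to $e^h$, where $h(x)=Oh_0(z)O$ and $O=I-2xx^T/|x|^2$. On the annulus $A_R=\{R<|x|<2R\}$, a change of variables gives
$$\big\||\partial h|+|h|/|x|\big\|_{L^n(A_R)}\le CR^{-1}.$$
The Hölder and Sobolev inequalities then give
$$\|\partial h\|_{L^{2n/3}(A_R)}+\|h\|_{L^{2n}(A_R)}\le CR^{-1/2}.$$
So $h$ agrees near infinity with an element of $\mathcal H$.

Put $N=M\setminus\{o\}$, and fix a smooth background metric $b$ on $N$ equal to $\delta$ for large $|x|$. An **end metric** is an admissible metric $\hat g$ on $N$ that equals $e^h$ near infinity for some $h\in\mathcal H$. The form $E_{\hat g}$ is bounded on $\dot H^1(N)\subset L^{2^*}(N)$. Call $\hat g$ **extremal** if
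$$E_{\hat g}(u)\ge S\|u\|^2_{L^{2^*}(\hat g)}\qquad\text{for all }u\in\dot H^1(N).$$
By the above and (C1), $g|_N$ is conformal to an extremal end metric.

We next improve the coordinates. Let
$$\mathcal DX=\nabla X+(\nabla X)^T-\tfrac2n(\operatorname{div}X)I$$
be the conformal Killing operator. As an endomorphism field, $\mathcal DX$ depends only on the conformal class of the metric. On $\mathbb R^n$,
$$\operatorname{div}\mathcal DX=\Delta X+(1-\tfrac2n)\nabla\operatorname{div}X.$$
This Lamé operator has a fundamental solution $K$ homogeneous of degree $2-n$, and its null solutions are biharmonic.

**Lemma 4.1.** *After pushing forward by finitely many gauge maps of the end and making a bounded conformal change, any end metric becomes an end metric with $\operatorname{div}h\in L^2(\mathbb R^n)$. These operations preserve extremality.*

*Proof.* Suppose $f=\operatorname{div}h\in L^{2n/j}$ for an integer $3\le j<n$. We improve $j$ to $j+1$. Since the hypothesis holds for $j=3$, this suffices.

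The solution of $\operatorname{div}\mathcal DX=f$ need not be Lipschitz, so we first truncate $f$. Let
$$P(x)=\int|x-y|^{1-n}|f(y)|\,dy.$$
This function is lower semicontinuous and lies in $L^{2n}$. For $t>0$, the set $Z=\{P\le t\}$ is therefore closed, and its complement has finite measure.

Put $f'=f\mathbf 1_Z$. If $x'$ is a nearest point of $Z$ to $x$, then $|x'-y|\le2|x-y|$ for all $y\in Z$. Hence, for every $x$,
$$\int|x-y|^{1-n}|f'(y)|\,dy\le2^{n-1}P(x')\le2^{n-1}t.\tag{4.1}$$

Define
$$X_0(x)=\int\big(K(x-y)-K(-y)\big)f'(y)\,dy.$$
The integral converges because $f'\in L^{2n/3}$. We have $\operatorname{div}\mathcal DX_0=f'$ and $X_0(0)=0$, and (4.1) gives $|DX_0|\le Ct$.

Let $X=\chi X_0$, where $\chi$ is a standard cutoff vanishing on a large ball $B_R$ and equal to $1$ outside $B_{2R}$. For small $t$, the map $\Psi=\mathrm{id}+X$ is a gauge map, and it extends by the identity to $N$. The Calderón–Zygmund and Hardy–Littlewood–Sobolev inequalities give
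$$D^2X\in L^{2n/j}\cap L^n,\qquad DX\in L^{2n/(j-2)}\cap L^\infty.$$
Moreover, $f-\operatorname{div}\mathcal DX$ lies in $L^n$ and vanishes outside a set of finite measure. So it lies in $L^s$ for all $1\le s\le n$.

Define the trace-free field $h'$ by
$$e^{h'}\circ\Psi=(\det D\Psi)^{2/n}(D\Psi)^{-T}e^h(D\Psi)^{-1}.$$
Then $h'\circ\Psi$ is a smooth function of $(h,DX)$ that equals $h$ when $DX=0$. The chain rule gives
$$(\partial h')\circ\Psi=\partial h-\partial\mathcal DX+O\big(|DX||\partial h|+(|h|+|DX|)|D^2X|\big).$$
It follows that $h'\in\mathcal H$. By Hölder's inequality the error term lies in $L^{2n/(j+1)}$, and therefore so does $\operatorname{div}h'$. Extremality is preserved by (C1) and (C4). ∎

## 5. Extremality forces finite energy

Put $\beta=\min(1,2^*-2)$. A trace-free symmetric field $h$ on the round sphere has a York decomposition $h=k+\mathcal DX$, with $k$ trace-free and divergence-free. Take $X$ orthogonal to the conformal Killing fields and set
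$$\phi=\frac{n-2}{2n}\operatorname{div}X.$$
Then $\int\phi=0$. The elliptic estimates for $\operatorname{div}\mathcal D$ give
$$\|\phi\|_{W^{1,s}}+\|k\|_{W^{1,s}}\le C_s\|h\|_{W^{1,s}},\qquad1<s<\infty.\tag{5.1}$$

**Lemma 5.1.** *If $|h|\le\Lambda$ and $\|h\|_{W^{1,n}(\mathbb S^n)}\le\eta\le1$, then*
$$E_{g_0e^h}(1+\phi)-S\|1+\phi\|_{2^*}^2\le-\frac{c_n}4\|k\|_{H^1}^2+C(n,\Lambda)\,\eta^\beta\|h\|^2_{H^1}.$$

No smallness of $h$ in $L^\infty$ is required.

*Proof.* We expand (2.1) and (2.2) with $b=g_0$. The part of $F$ quadratic in $h$ is
$$-\tfrac14|\nabla h|^2+\tfrac12\nabla_lh_{ki}\nabla_kh_{li}+\tfrac{n-1}2|h|^2.$$
On the unit sphere, $\int\nabla_lh_{ki}\nabla_kh_{li}=\int(|\operatorname{div}h|^2-n|h|^2)$. The constant and linear terms on the left side of the lemma vanish, and the quadratic term is
$$Q(h,\phi)=\int\Big(|\nabla\phi|^2-n\phi^2-2c_n\langle\operatorname{div}h,\nabla\phi\rangle-\frac{c_n}4\big(|\nabla h|^2-2|\operatorname{div}h|^2+2|h|^2\big)\Big).$$

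To bound the remainder, put $Z=|h|+|\phi|$ and $W=Z+|\nabla h|+|\nabla\phi|$. Since $|h|\le\Lambda$, the remainder in the integrand of (2.1) is at most $C(Z+Z^2)W^2$. By Hölder's inequality and (5.1),
$$\int(Z+Z^2)W^2\le\|Z\|_{2^*}\|W\|_2\|W\|_n+\|Z\|_{2^*}^2\|W\|_n^2\le C\eta\|h\|^2_{H^1}.$$
The second-order Taylor remainder of $|1+\phi|^{2^*}$ is at most $C(|\phi|^{2+\beta}+|\phi|^{2^*})$. So the remainder in $\|1+\phi\|_{2^*}^2$ is at most $C\|\phi\|_{H^1}^{2+\beta}\le C\eta^\beta\|h\|_{H^1}^2$.

It remains to evaluate $Q$. By density we may take $h$ smooth. The diffeomorphism-invariant functional
$$\gamma\mapsto c_n\int R_\gamma\,dv_\gamma-S\operatorname{Vol}(\gamma)^{(n-2)/n}$$
is critical at $g_0$. Its Hessian there thus has all Lie derivatives of $g_0$ in its kernel. The number $Q(h,\phi)$ is half this Hessian evaluated on
$$h+\tfrac4{n-2}\phi\,g_0=k+\operatorname{Lie}_Xg_0.$$
Therefore $Q(h,\phi)=Q(k,0)=-\frac{c_n}4\int(|\nabla k|^2+2|k|^2)$. ∎

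**Proposition 5.2.** *If an extremal end metric satisfies $\operatorname{div}h\in L^2$, then $\partial h\in L^2$.*

*Proof.* For $n=3$ this is part of the definition of $\mathcal H$, so let $n\ge4$.

For large $R$, let $H=\chi h$, where $\chi$ is a standard cutoff vanishing on $B_R$ and equal to $1$ outside $B_{2R}$. Below, $C$ depends only on $n$ and $\|h\|_\infty$. The constant $C_R$ may also depend on $R$ and $h$. Neither depends on the scale $\lambda\ge3R$.

Define
$$I(r)=\int_{B_r}|\partial H|^2,\qquad m(r)=\sup_{\rho\ge r}(r/\rho)^{n-3}I(\rho).$$
The function $m$ is finite because $\partial H\in L^{2n/3}$. It satisfies $I\le m$, and $m(tr)\le t^{n-3}m(r)$ for $t\ge1$.

The means of $H$ on $B_\rho$ tend to zero as $\rho\to\infty$. By Poincaré's inequality, the mean on $B_r$ is therefore bounded by
$$C\sum_{j\ge0}(2^jr)^{1-n/2}I(2^jr)^{1/2}\le Cr^{1-n/2}m(r)^{1/2}\sum_{j\ge0}2^{-j/2}.$$
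Consequently
$$r^{-2}\int_{B_r}|H|^2\le Cm(r).\tag{5.2}$$

*Step 1: transfer to a sphere.* Let $\omega=2\lambda/(\lambda^2+|x|^2)$. Then $g_\lambda=\omega^2\delta$ is a unit round metric on $\mathbb R^n\cup\{\infty\}$. Both $\omega$ and $|\partial\log\omega|$ are at most $C/(\lambda+|x|)$. Regarding $H$ as an endomorphism field, we get
$$\|H\|^s_{W^{1,s}(g_\lambda)}\le C\int\Big(|\partial H|+\frac{|H|}{\lambda+|x|}\Big)^s\omega^{n-s}\,dx.$$
We use this with three exponents.

* For $s=n$, it gives $\|H\|_{W^{1,n}(g_\lambda)}\le\eta$, where $\eta=\eta(R)\to0$ as $R\to\infty$. This uses $\partial h\in L^n$ and $h\in L^{2n}$.
* For $s=2n/3$, Hardy's inequality gives $\|H\|_{W^{1,2n/3}(g_\lambda)}\le C_R\lambda^{-1/2}$.
* For $s=2$, splitting into dyadic annuli and using (5.2) gives
$$\lambda^{n-2}\|H\|^2_{H^1(g_\lambda)}\le C\sum_{j\ge0}2^{-j(2n-4)}m(2^j\lambda)\le Cm(\lambda).$$

Let $H=k+\mathcal DX$ be the York decomposition with respect to $g_\lambda$, with associated function $\phi$. Put
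$$u=(\lambda\omega)^{(n-2)/2}(1+\phi)\in\dot H^1(\mathbb R^n).$$
Conformal covariance applies to $u$ by density, since a point has zero capacity. Also $\int_{B_\lambda}|\partial k|^2\le C\lambda^{n-2}\|k\|^2_{H^1(g_\lambda)}$. So Lemma 5.1 yields
$$E_{e^H}(u)-S\|u\|^2_{2^*}\le-C^{-1}\int_{B_\lambda}|\partial k|^2+C\eta^\beta m(\lambda).\tag{5.3}$$

*Step 2: use extremality.* By (5.1) and the Sobolev inequality on the sphere, the Euclidean norms of $\phi$ satisfy
$$\|\partial\phi\|_{L^n(\mathbb R^n)}\le C\eta,\qquad\|\phi\|_{L^{2n}(B_\lambda)}\le C\lambda^{1/2}\|\phi\|_{W^{1,2n/3}(g_\lambda)}\le C_R.$$
Hence $\|u\|_{H^1(B_{3R})}\le C_R$.

Let $\zeta$ be a cutoff vanishing on $B_{2R}$ and equal to $1$ outside $B_{3R}$. Replacing $u$ by $\zeta u$ changes the left side of (5.3) by at most $C_R$. For the norm term, this uses the subadditivity of $t\mapsto t^{2/2^*}$.

The function $\zeta u$ is supported where $e^H$ is the given extremal metric. Thus the left side of (5.3) is at least $-C_R$, and
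$$\int_{B_\lambda}|\partial k|^2\le C\eta^\beta m(\lambda)+C_R.\tag{5.4}$$

*Step 3: a Campanato iteration.* We now use Euclidean operators. The identity $H=k+\mathcal DX$ still holds, because $\mathcal D$ is conformally invariant. Set
$$X_1=K*\big(\mathbf 1_{B_\lambda}(\operatorname{div}H-\operatorname{div}k)\big),\qquad H_1=k+\mathcal DX_1.$$
By the $L^2$ Calderón–Zygmund estimate, (5.4) and the hypothesis $\operatorname{div}h\in L^2$,
$$\int_{B_\lambda}|\partial H_1|^2\le C\eta^\beta m(\lambda)+C_R.$$

The field $H_2=H-H_1=\mathcal D(X-X_1)$ is biharmonic on $B_\lambda$. Hence $\int_{B_{\theta\lambda}}|\partial H_2|^2\le C\theta^n\int_{B_\lambda}|\partial H_2|^2$ for $0<\theta\le\frac12$. Combining these estimates,
$$I(\theta\lambda)\le C(\theta^n+\eta^\beta)m(\lambda)+C_R\le C(\theta^3+\theta^{3-n}\eta^\beta)\,m(\theta\lambda)+C_R.$$

Choose $\theta$ small, and then $R$ large, so that the last coefficient is at most $\frac12$. Then $I(\rho)\le\frac12m(\rho)+C_R$ for all $\rho\ge3R$. Multiply by $(r/\rho)^{n-3}$ and take the supremum over $\rho\ge r\ge3R$. This gives $m(r)\le\frac12m(r)+C_R$. Since $m(r)$ is finite, $I(r)\le2C_R$ for all large $r$. ∎

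## 6. The mass vanishes

Say that an end metric $\hat g$ has **finite energy** if $\partial h\in L^2$. In that case $h/|x|\in L^2$ by Hardy's inequality, and
$$V\in L^2\cap L^n,\qquad F\in L^1\cap L^{n/2}.$$
Formula (2.1) therefore defines a bounded quadratic form on $\mathbb R\oplus\dot H^1(N)$. Set
$$\mu(\hat g)=\inf\{E_{\hat g}(v):v\in1+\dot H^1(N)\}.$$
Up to a positive factor, $-\mu$ plays the role of the mass.

**Lemma 6.1.** *Suppose $\hat g$ has finite energy and $E_{\hat g}(\psi)>0$ for all nonzero $\psi\in\dot H^1(N)$. Then $E_{\hat g}$ is coercive on $\dot H^1(N)$, and $\mu(\hat g)\le0$. The infimum is attained by a unique $v$, and $v\ge0$.*

*Proof.* Cut off $h$ at radii tending to infinity, and then mollify. This gives smooth metrics $g_j$, Euclidean near infinity and uniformly equivalent to $b$. They satisfy $g_j\to\hat g$ a.e. and $\nabla^bg_j\to\nabla^b\hat g$ in $L^2\cap L^n$. Here we use that $h/|x|\in L^2\cap L^n$ near infinity.

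Consequently $V_j\to V$ in $L^2\cap L^n$ and $F_j\to F$ in $L^1\cap L^{n/2}$. If $v_j\rightharpoonup v$ in $\mathbb R\oplus\dot H^1$, the lower-order terms of (2.1) converge and the leading term is lower semicontinuous. So
$$E_{\hat g}(v)\le\liminf E_{g_j}(v_j).\tag{6.1}$$

The forms $E_{g_j}$ are uniformly coercive on $\dot H^1$ for large $j$. Otherwise, along a subsequence, there are unit vectors $\psi_j\rightharpoonup\psi$ with $\limsup E_{g_j}(\psi_j)\le0$. By (6.1), $\psi=0$. The lower-order terms then tend to zero, contradicting uniform ellipticity. The same argument shows that $E_{\hat g}$ is coercive.

Thus $\mu(\hat g)$ and $\mu(g_j)$ have unique minimizers $v$ and $v_j$, and the $v_j$ are bounded in $\mathbb R\oplus\dot H^1$. The minimizers are nonnegative, since taking absolute values preserves both $1+\dot H^1$ and the energy.

Each $v_j$ solves $L_{g_j}v_j=0$, so it is smooth and positive. It is harmonic near infinity, where $v_j=1+\alpha_j|x|^{2-n}+O(|x|^{1-n})$. The positive mass theorem for $v_j^{4/(n-2)}g_j$ gives $\alpha_j\ge0$. Integrating by parts,
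$$E_{g_j}(v_j)=-(n-2)|\mathbb S^{n-1}|\,\alpha_j\le0.$$
Now apply (6.1) to a weakly convergent subsequence of $(v_j)$. ∎

**Lemma 6.2.** *If $\hat g$ is extremal and has finite energy, then $\mu(\hat g)\ge0$.*

*Proof.* Let $U=(1+|x|^2/\lambda^2)^{-(n-2)/2}$ on $\mathbb R^n$, so that $\int|\partial U|^2=S\|U\|_{2^*}^2$. Define $\tilde U$ on $N$ by replacing $|x|$ with a fixed smooth function equal to $|x|$ near infinity. As $\lambda\to\infty$, both $U$ and $\tilde U$ tend to $1$ in $C^1_{loc}$.

Fix $\psi\in C_c^\infty(N)$. We have $\int F\tilde U^2\to\int F$ by dominated convergence. So (2.2) and an integration by parts give
$$E_{\hat g}(\tilde U+\psi)=\int_{\mathbb R^n}|\partial U|^2+E_{\hat g}(1+\psi)+\int_{\mathbb R^n}(e^{-h}-I)^{ij}T_{ij}+o(1),$$
where
$$T_{ij}=\partial_iU\,\partial_jU-c_n\partial_i\partial_j(U^2)=\frac{2(n-2)c_n}{\lambda^2}\Big(1+\frac{|x|^2}{\lambda^2}\Big)^{1-n}\delta_{ij}.$$
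Since $\operatorname{tr}(e^{-h}-I)=O(|h|^2)$, the last integrand is bounded by $C|h|^2\min(\lambda^{-2},|x|^{-2})$. Its integral tends to zero because $h/|x|\in L^2$.

Also $\int_N|\tilde U+\psi|^{2^*}dv_{\hat g}=\int_{\mathbb R^n}U^{2^*}+O(1)$, and $\int U^{2^*}$ is a constant multiple of $\lambda^n$. Therefore $\|\tilde U+\psi\|_{2^*}^2=\|U\|^2_{2^*}+O(\lambda^{-2})$. Extremality now gives
$$0\le E_{\hat g}(\tilde U+\psi)-S\|\tilde U+\psi\|^2_{2^*}\longrightarrow E_{\hat g}(1+\psi).$$
The lemma follows by density. ∎

**Proposition 6.3.** *For every good point $o$ there is a function $G_o$ on $M\setminus\{o\}$, with $\log G_o\in W^{1,n}_{loc}$ and $L_gG_o=0$, such that $G_o^{4/(n-2)}g$ is Ricci-flat.*

*Proof.* By Lemma 4.1 and Proposition 5.2, gauge maps and a conformal change turn $g|_N$ into an extremal end metric $\hat g$ of finite energy. Lemmas 6.1 and 6.2 give $\mu(\hat g)=0$. The minimizer $v$ solves $L_{\hat g}v=0$, so $\log v\in W^{1,n}_{loc}$ by Lemma 2.1.

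Let $\kappa$ be a smooth compactly supported symmetric tensor. For small $t$, the metric $\hat g+t\kappa$ is an end metric of finite energy. Its quadratic form depends smoothly on $t$ in operator norm. Hence the form stays coercive on $\dot H^1$, and its minimizer depends smoothly on $t$.

By Lemma 6.1, $\mu(\hat g+t\kappa)\le0=\mu(\hat g)$. Therefore
$$0=\frac d{dt}\Big|_{t=0}\mu(\hat g+t\kappa)=\frac d{dt}\Big|_{t=0}E_{\hat g+t\kappa}(v).$$
By (C3), the Einstein tensor of $v^{4/(n-2)}\hat g$ vanishes. As $n\ge3$, so does its Ricci tensor. Pull back using (C1) and (C4). ∎

## 7. The conformal map to the sphere

Fix a good point $o$. Put $N=M\setminus\{o\}$ and $\gamma=G_o^{4/(n-2)}g$. In this section, norms and covariant derivatives refer to $\gamma$.

**Lemma 7.1.** *Let $\xi\ne o$ be good. After multiplying $G_\xi$ by a positive constant, the function*
$$\sigma_\xi=(G_o/G_\xi)^{2/(n-2)}$$
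*extends continuously to $N$, has $\partial\sigma_\xi\in\mathcal W$, and satisfies*
$$\nabla^2\sigma_\xi=2\gamma,\qquad|d\sigma_\xi|^2=4\sigma_\xi.\tag{7.1}$$
*It vanishes exactly at $\xi$. Moreover, $1/\sigma_\xi$ is of class $W^{1,s}$ near $o$ for all $s<\infty$, and vanishes at $o$.*

*Proof.* On $M\setminus\{o,\xi\}$, Lemma 2.1 shows that $\sigma=\sigma_\xi$ is positive, continuous and in every $W^{1,s}_{loc}$. Both $\gamma$ and $\sigma^{-2}\gamma$ are Ricci-flat. The trace of (C2) gives $\sigma\Delta\sigma=\frac n2|d\sigma|^2$, and then (C2) gives
$$\nabla^2\sigma=\frac{|d\sigma|^2}{2\sigma}\,\gamma.$$
The Christoffel symbols lie in $L^n_{loc}$, so $\partial\sigma\in\mathcal W$. We may therefore differentiate, and find $d(|d\sigma|^2/\sigma)=0$. Thus $|dr|$ is constant, where $r=\sqrt\sigma$.

Near $\xi$, it follows that $|\partial r|\le CG_o^{2/(n-2)}$, which lies in every $L^s$. Hence $r$ extends across $\xi$ as a continuous function in every $W^{1,s}$.

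Suppose $r(\xi)>0$. Then $G_\xi=r^{2-n}G_o$ is of class $H^1$ near $\xi$, and so $G_\xi\in H^1(M)$. A point has zero capacity, so $L_gG_\xi=0$ on all of $M$. Then $E_g(G_\xi)=0$, contradicting $Y(g)>0$.

Therefore $r(\xi)=0$. In particular the constant $|dr|$ is nonzero, and we normalize it to $1$. This gives (7.1) away from $\xi$. By the first equation, $\partial^2\sigma\in L^s$ up to $\xi$ for $s<n$, so the equations extend across $\xi$. Exchanging $o$ and $\xi$ gives the last assertion. ∎

**Lemma 7.2.** *Fix a good point $\xi_0\neq o$. There is a homeomorphism $y:N\to\mathbb R^n$, with $\partial y\in\mathcal W$, such that*
$$\nabla^2y^a=0,\qquad\gamma=\sum_a dy^a\otimes dy^a,\qquad\sigma_{\xi_0}=|y|^2.$$

*Proof.* Let $\mathcal P$ be the space of functions $f$ on $N$ with $f,\partial f\in\mathcal W$ and $\nabla^2f=0$. For $f,f'\in\mathcal P$, the function $\langle df,df'\rangle$ is constant. So $\mathcal P/\mathbb R$ is an inner product space of some dimension $\ell\le n$. Choose representatives $y=(y^1,\dots,y^\ell)$ of an orthonormal basis.

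By (7.1), $d\langle d\sigma_{\xi_0},dy^a\rangle=2dy^a$. Adding constants to the $y^a$, we may assume $\langle d\sigma_{\xi_0},dy^a\rangle=2y^a$. The continuous function $\tau=\sigma_{\xi_0}-|y|^2$ then satisfies
$$\langle d\tau,dy^a\rangle=0,\qquad|d\tau|^2=4\tau.$$
In particular $\tau\ge0$.

For each good $\xi\in N$ we have $\sigma_\xi-\sigma_{\xi_0}\in\mathcal P$. Hence
$$\sigma_\xi=\tau+|y-a|^2+c$$
for some $a\in\mathbb R^\ell$ and $c\in\mathbb R$. The second equation in (7.1) forces $c=0$. Evaluating at $\xi$ gives $\tau(\xi)=0$ and $a=y(\xi)$.

Good points are dense, so $\tau\equiv0$ and
$$\sigma_\xi=|y-y(\xi)|^2.\tag{7.2}$$
Taking Hessians gives $\gamma=\sum dy^a\otimes dy^a$. In particular $\ell=n$.

In a chart, $\det Dy/\sqrt{\det\gamma}$ belongs to $\mathcal W$ and takes only the values $\pm1$. It is therefore locally constant. Also $Dy^TDy$ is a positive multiple of the uniformly elliptic matrix $(g_{ij})$. So $y$ is locally a nonconstant quasiregular map: after choosing an orientation, $|Dy|^n\le C\det Dy$ a.e. Such maps are open by Reshetnyak's theorem [Re].

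The map $y$ is proper, because $|y|^2=\sigma_{\xi_0}\to\infty$ at $o$. Being open and proper, it is onto.

Suppose $y(x_1)=y(x_2)$ with $x_1\ne x_2$, and choose disjoint open neighborhoods $O_1,O_2$ of these points. The set $O_1\cap y^{-1}(y(O_2))$ is open and nonempty, so it contains a good point $\xi$. By (7.2), $\sigma_\xi$ has a second zero in $O_2$, contradicting Lemma 7.1. Hence $y$ is injective. ∎

## 8. Proof of Theorem A

Suppose first that $Y(g)\ge S$. Compose $y$ with inverse stereographic projection, and send $o$ to the pole. This defines a homeomorphism $\Phi:M\to\mathbb S^n$ with $\Phi^*g_0=u^{4/(n-2)}g$, where
$$u=G_o\Big(\frac2{1+\sigma_{\xi_0}}\Big)^{\frac{n-2}2}=G_{\xi_0}\Big(\frac2{1+\sigma_{\xi_0}^{-1}}\Big)^{\frac{n-2}2}.$$
The first expression controls $u$ away from $o$, and the second controls it near $o$. Together they show that $\log u\in W^{1,n}(M)$.

The metric $\gamma$ is scalar-flat, and the forms $dy^a$ are parallel and orthonormal. By the chain rule and (C1),
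$$L_gu=\tfrac{n(n-2)}4u^{2^*-1}$$
on $N$, and hence on $M$. The area formula gives $\int u^{2^*}dv_g=|\mathbb S^n|$. Testing the equation with $u$ shows that its Yamabe quotient equals $S$. Thus $Y(g)=S$, and $u$ is a minimizer.

Regard $\Phi$ as a map into $\mathbb R^{n+1}$, and put $\tilde g=u^{4/(n-2)}g$. Away from $o$, the chain rule gives
$$|\partial\Phi|\le Cu^{2/(n-2)},\qquad\partial_i\partial_j\Phi=\tilde\Gamma^k_{ij}\partial_k\Phi-\tilde g_{ij}\Phi.\tag{8.1}$$
Since $\tilde\Gamma\in L^n$ and a point is removable, $\Phi\in W^{2,s}(M)$ for all $s<n$. This proves (1).

Together with Proposition 3.2, we now have a nonnegative minimizer in every case. Normalized by $\|u\|_{2^*}=1$, it solves $L_gu=fu$ with $f=Y(g)u^{4/(n-2)}\in L^{n/2}$. Lemma 2.1 gives $\log u\in W^{1,n}$. By (C1), the metric $u^{4/(n-2)}g$ has scalar curvature $Y(g)/c_n$. This proves (2).

For (3), note that $u$, and hence $f$, lies in every $L^s$. If $g\in W^{1,p}$ with $p>n$, Lemma 2.1 gives $\log u\in W^{1,p}$. In the equality case, (8.1) then gives $\Phi\in W^{2,p}\subset C^1$. Its differential is invertible everywhere because $\Phi^*g_0=\tilde g$.

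Finally, let $g\in W^{k,q}$ with $k\ge2$ and $q>n/2$. Then $g\in W^{1,2q}$, so $u$ is continuous and positive, and
$$\Delta_gu=c_nR_gu-Y(g)u^{2^*-1}\in L^q.$$
For such metrics and $2\le j\le k$, a bounded $u$ with $\Delta_gu\in W^{j-2,q}$ lies in $W^{j,q}$; see [ACR3, §2.2]. Induction on $j$, using Sobolev multiplication, gives $u\in W^{k,q}$. ∎

## 9. Proof of Theorem B

Fix a nonzero $\chi\in C_c^\infty(B_1)$ and a constant $A$. Put
$$h_k=k^{-1}A\,\chi(x)\sin(kx_3)\operatorname{diag}(2,-2,0,\dots,0).$$
As $k\to\infty$, we have $h_k\to0$ uniformly, $|\partial h_k|\le C$ and $|\partial^2h_k|\le Ck$. By (2.2), $V\rightharpoonup0$ and $F=-2A^2\chi^2\cos^2(kx_3)+O(1/k)$. Hence
$$E_{e^{h_k}}(\chi)\to\int\big(|\partial\chi|^2-c_nA^2\chi^4\big).$$
Fix $A$ and $k_0$ so large that $E_{e^{h_k}}(\chi)\le-\|\chi\|_{2^*}^2$ for all $k\ge k_0$.

For $j\ge1$ choose a ball $D_j\subset\{2^{-j}<|x|<2^{1-j}\}$ with center $x_j$. Given $t_j\in(0,1]$ and radii $r_j\le e^{-j}$ with $B_{r_j}(x_j)\subset D_j$, put
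$$g=e^h,\qquad h(x)=\sum_jt_j\,h_{k_0+j}\Big(\frac{x-x_j}{r_j}\Big).$$
This metric is continuous, and it is smooth outside the origin. The $j$th summand has first derivatives of size $O(r_j^{n/p-1})$ in $L^p$, and second derivatives of size $O(j\,r_j^{n/q-2})$ in $L^q$. So $g$ has the stated Sobolev regularity.

**Proof of (1).** Take $t_j=1$, and insert this metric into a flat coordinate ball of a smooth metric on $M$. By scaling, there are nonzero $\varphi_j\in C_c^\infty(D_j)$ with $E_g(\varphi_j)\le-\|\varphi_j\|_{2^*}^2$.

Suppose $\tilde g=u^{4/(n-2)}g$ has constant scalar curvature $\rho$ outside the origin. Then
$$E_g(\varphi_j)=E_{\tilde g}(\varphi_j/u)\ge-c_n|\rho|\operatorname{Vol}_{\tilde g}(D_j)^{2/n}\|\varphi_j\|_{2^*}^2.$$
The volumes of the disjoint balls $D_j$ are thus bounded below by a positive constant. So $\tilde g$ has infinite volume.

**Proof of (2).** We work on $\mathbb R^n$ and compactify stereographically. The Sobolev inequality on dyadic annuli and Hardy's inequality give
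$$\sum_j\|u\|^2_{L^{2^*}(D_j)}\le C\|\partial u\|_2^2.$$
Since $\|\partial h\|_{L^n(D_j)}\le C$, the form $E_g$ is bounded on $\dot H^1(\mathbb R^n)$.

Let $\varepsilon_j=2^{-j-2}S$, so that $\sum\varepsilon_j=S/4$. The Yamabe constant of $e^{th_{k_0+j}}$ is continuous in $t$. It equals $S$ at $t=0$ and is negative at $t=1$. Choose $t_j$ so that it equals $S/2+2\varepsilon_j$.

We use logarithmic cutoffs, as in Kobayashi's connected sum argument [Ko]. Choose $\theta_j\in C_c^\infty(D_j)$ equal to $\pi/2$ near $x_j$, with $\|\partial\theta_j\|_n^2\le\varepsilon_j$. Take $r_j$ so small that $\theta_j=\pi/2$ on $B_{r_j}(x_j)$, and that $D_j$ supports a rescaled test function with quotient at most $S/2+3\varepsilon_j$. Then $Y(g)\le S/2$.

Put $\chi_j=\sin\theta_j$ for $j\ge1$ and $\chi_0=\cos\sum_j\theta_j$. Then $\sum_{j\ge0}\chi_j^2=1$, and
$$\int|\partial\theta_j|^2u^2\le\varepsilon_j\big(\|\chi_0u\|_{2^*}^2+\|\chi_ju\|_{2^*}^2\big).$$
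The metric is Euclidean wherever $\chi_0\neq0$ or $\partial\theta_j\ne0$. By (3.1), every nonzero $u$ therefore satisfies
$$E_g(u)\ge\frac{3S}4\|\chi_0u\|^2_{2^*}+\sum_{j\ge1}\Big(\frac S2+\varepsilon_j\Big)\|\chi_ju\|^2_{2^*}>\frac S2\|u\|^2_{2^*}.$$
Hence $Y(g)=S/2$, and it is not attained. ∎
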